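\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\As}{\mathrm{As}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Tcal}{\mathcal{T}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\Ical}{\mathcal{I}}
\newcommand{\Vcal}{\mathcal{V}}
\newcommand{\Zcal}{\mathcal{Z}}
\newcommand{\Pscr}{\mathscr{P}}

\title{Periods and Simultaneous Non-vanishing}
\author{Claude}
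\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fix finitely many pairs $(g_i,h_i)$ of holomorphic newforms of arbitrary weights and levels, with inverse characters, such that $g_i$ and $h_i$ are neither twists of each other nor dihedral for the same field. We prove that in every large even weight there is an eigenform $f$ of level one for which all the central values $L(f\otimes g_i\otimes h_i,\frac12)$ are non-zero. More precisely, each of them vanishes for only finitely many $f$ of bounded $2$-adic slope. The same holds for Asai lifts of Hilbert modular forms. The proof reads the periods as poles along the $2$-adic eigencurve and uses a symmetry which exchanges two slopes.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Non-vanishing is one of the main applications of reciprocity formulae for moments of $L$-functions. Blomer, Li and Miller \cite{BLM} used such a formula to find non-zero central values on $\GL_4\times\GL_2$, and Jana and Nunes \cite{JN} to make two Rankin--Selberg values non-zero at the same time. For triple products, Zacharias \cite{Z} obtained a re-expansion of the first moment by applying Parseval's formula to one period in two ways. Assing and Blomer \cite{AB} recently proved non-vanishing and subconvexity for Asai $L$-functions twisted by $\GL_2$ forms, together with the joint equidistribution of two of the underlying cycles.

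Parseval's formula has room for two periods, so it can show that two triple product values are simultaneously non-zero. It says nothing about three. Nor can the corresponding moment be computed by present methods: a product of $r$ such values has conductor the $4r$-th power of the size of the family.

In this paper we treat an arbitrary number of values. Let $E$ be $\Q\times\Q$ or a real quadratic field. Let $\Pi$ be a holomorphic cuspidal representation of $\GL_2(\A_E)$ whose central character is trivial on $\A_\Q^\times$. If $E=\Q\times\Q$, then $\Pi$ is a pair of newforms $(g,h)$ and its Asai lift $\As\,\Pi$ is $g\otimes h$. We impose two conditions on $\Pi$, stated in Section \ref{SectionHilbert}, which exclude zeros forced by root numbers. For $f$ running over the normalized cuspidal eigenforms of level one and all weights, we show (Theorem \ref{Theorem}) that
\begin{equation}\label{Eq1}
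\#\big\{f\ :\ v_2(a_2(f))\leqslant H,\quad L(\As\,\Pi\otimes f,\tfrac12)=0\big\}<\infty\qquad\text{for every }H.
\end{equation}
It follows (Corollary \ref{Corollary}) that for any $\Pi_1,\dots,\Pi_r$, and in every sufficiently large even weight, there is an $f$ with
\begin{equation}\label{Eq2}
\prod_{i=1}^r L(\As\,\Pi_i\otimes f,\tfrac12)\neq0.
\end{equation}

As in \cite{Z}, the argument rests on the uniqueness of local trilinear forms and on a symmetry of the period. Here the symmetry exchanges two slopes instead of two primes. By Buzzard and Kilford \cite{BK}, the $2$-adic eigencurve is, near the boundary of weight space, a union of annuli $\Zcal_1,\Zcal_2,\dots$ A newform of level $8$ and weight $i+i'+1$ gives one point on $\Zcal_i$ and one on $\Zcal_{i'}$, and the period vanishes at both or at neither. Thus a single non-zero period spreads to the whole curve. This way of travelling on the eigencurve is the ``ping-pong'' which Newton and Thorne \cite{NT} introduced to propagate symmetric power functoriality.

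\subsection{Some remarks}
\noindent 1) Some hypothesis on $\Pi$ is needed. If $h=\overline g$, then $L(f,\frac12)$ is a factor of the triple product and vanishes in weight $2 \bmod 4$. If $g$ and $h$ have complex multiplication by the same field, the triple product has two factors of root number $-1$ in large weight.

\smallskip
\noindent 2) The first of these degenerate cases gives \eqref{Eq1} and \eqref{Eq2} for the $\GL_3\times\GL_2$ values $L(\Ad\,g\otimes f,\frac12)$ in weights divisible by $4$. The levels of the fixed forms are arbitrary, including at $2$, and weight one is allowed.

\smallskip
\noindent 3) Statement \eqref{Eq1} is the analogue for triple products of Greenberg's conjecture \cite{Gr} on generic non-vanishing in families, for every $2$-adic Coleman family of tame level one. Triple product $p$-adic $L$-functions of finite slope were constructed by Andreatta and Iovita \cite{AI} and by Graham, Pilloni and Rodrigues Jacinto \cite{GPR}, following Urban \cite{U}. Section \ref{SectionLocal} uses their ideas. We give a direct proof because we need $p=2$, Hilbert forms and arbitrary ramification.

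\smallskip
\noindent 4) We do not obtain a positive proportion of non-vanishing, nor an explicit bound in \eqref{Eq1}. The method does not apply to Maass forms or to the prime level aspect.

\section{Automorphic Preliminaries}

\subsection{Notations and conventions}

\subsubsection{The prime $2$} We fix a field isomorphism $\C\cong\C_2$ and use it without further mention. The valuation on $\C_2$ is $v$, with $v(2)=1$. We put $\|x\|=2^{-v(x)}$ and write $\Ocal$ for the valuation ring. The functions on a rigid space $\Dcal$ form the ring $A(\Dcal)$.

\subsubsection{The quadratic algebra} For $\xi\in E$, we denote by $\xi_1,\xi_2$ its two real images and by $\xi'$ its conjugate. We write $\xi\gg0$ if $\xi_1,\xi_2>0$, and we put $E_\ell=E\otimes\Q_\ell$. Fix $\delta\in E^\times$ with $\Tr\,\delta=0$ and $\|\delta_1\|\geqslant1$. The coordinate $b(\xi)$ on $E$ or $E_2$ is defined by
$$\xi=b(\xi)\delta+\tfrac12\Tr\,\xi .$$

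\subsubsection{Kirillov models} We use the standard additive character of $\A_\Q/\Q$ and its composition with $\Tr$. Vectors at finite places are identified with their functions in the Kirillov model. Put $a(y)=\mathrm{diag}(y,1)$, and let $n(x)$ be the upper unipotent matrix with entry $x$. Hecke eigenvalues $\lambda$ are normalized unitarily.

\subsection{Hilbert modular forms}\label{SectionHilbert}
Throughout, $\Pi$ is a cuspidal representation of $\GL_2(\A_E)$ generated by a holomorphic form of weights $k_1,k_2\geqslant1$. Its central character has finite order and is trivial on $\A_\Q^\times$. In particular $k_0=k_1+k_2$ is even. The two hypotheses are as follows.
\begin{enumerate}
\item[(H1)] No Hecke character $\eta\neq1$ of $E$ which is trivial on $\A_\Q^\times$ satisfies $\Pi\otimes\eta\cong\Pi$.
\item[(H2)] The Galois conjugate of $\Pi$ is not a twist of $\Pi$.
\end{enumerate}
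For a pair $(g,h)$, they say that $g$ and $h$ are not dihedral for the same quadratic field and are not twists of each other.

A vector $W$ in the finite part $\Pi_{\mathrm{fin}}$ gives a classical cusp form on a congruence subgroup,
$$\Phi_W(z_1,z_2)=\sum_{\xi\gg0}a_W(\xi)e^{2\pi i(\xi_1z_1+\xi_2z_2)},\qquad a_W(\xi)=\xi_1^{k_1/2}\xi_2^{k_2/2}W(\xi).$$
The numbers $\|a_W(\xi)\|$ are bounded, because spaces of Hilbert modular forms have bases with algebraic integer coefficients \cite{Ra}.

\subsection{Integral representations of triple product $L$-functions}\label{SectionIntegral}
Put $q=e^{2\pi iz}$ and $X=-1/(4\pi\,\mathrm{Im}\,z)$. Let $\tau\geqslant0$ be an integer and $k=k_0+2\tau$. Apply the Maass--Shimura raising operator $\tau$ times to $\Phi_W$ in the variable $z_1$ and restrict to the diagonal. The result is the nearly holomorphic form of weight $k$
\begin{equation}\label{Raising}
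\mathbf D_\tau(W)=\sum_{\xi\gg0}a_W(\xi)\sum_{l\geqslant 0}p_l(\tau)\,\xi_1^{\tau-l}X^lq^{\Tr\,\xi},
\qquad p_l(\tau)=\binom{\tau}{l}\prod_{i=1}^l(k_1+\tau-i).
\end{equation}
Its holomorphic projection is the cusp form
\begin{equation}\label{Bracket}
[W]_\tau=\sum_{l=0}^{\tau}\frac{(-1)^lp_l(\tau)}{d_l(k)}\sum_{\xi\gg0}a_W(\xi)\,\xi_1^{\tau-l}(\Tr\,\xi)^l q^{\Tr\,\xi},
\qquad d_l(k)=\prod_{i=1}^l(k-1-i).
\end{equation}
This is the Rankin--Cohen bracket \cite{Co}. The sum over $l$ is hypergeometric. Up to a non-zero factor, the $n$-th coefficient of $[W]_\tau$ is therefore
\begin{equation}\label{Jacobi}
\sum_{\xi\gg0,\ \Tr\,\xi=n}a_W(\xi)\,P_\tau^{(k_1-1,k_2-1)}(1-2\xi_1/n),
\end{equation}
where $P_\tau^{(\cdot,\cdot)}$ is the Jacobi polynomial.

In adelic terms, $W\mapsto[W]_\tau$ is an equivariant map from $\Pi_{\mathrm{fin}}$ to the holomorphic cusp forms of weight $k$ on $\PGL_2(\A_\Q)$. Fix a vector $W^{(2)}\in\bigotimes_{\ell\neq2}\Pi_\ell$ invariant under $\GL_2(\Z_\ell)$ for all odd $\ell$. Let $\mathscr A_k$ be the set of cuspidal representations of $\PGL_2(\A_\Q)$ of weight $k$ which are unramified at all odd primes. Projection onto $\pi\in\mathscr A_k$ gives a $\GL_2(\Q_2)$-equivariant map $B_\pi:\Pi_2\to\pi_2$. For $n=2^jN$ with $N$ odd, we have
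\begin{equation}\label{Decomposition}
a_n\big([W^{(2)}\otimes W_2]_\tau\big)=n^{k/2}\sum_{\pi\in\mathscr A_k}\frac{\lambda_\pi(N)}{\sqrt N}\,B_\pi(W_2)(n).
\end{equation}
We call $\pi$ \emph{visible} if $B_\pi\neq0$. This notion depends on $W^{(2)}$.

\begin{proposition}\label{PropIchino}
If $\pi$ is visible, then $L(\As\,\Pi\otimes\pi,\frac12)\neq0$.
\end{proposition}
\begin{proof}
The integral of $\varphi\cdot\varphi_\pi$ over $\PGL_2(\Q)\backslash\PGL_2(\A_\Q)$ is non-zero for some $\varphi\in\Pi$ and $\varphi_\pi\in\pi$. By Ichino's formula \cite[Theorem 1.1]{I} for the cubic algebra $E\times\Q$, its absolute square is a finite multiple of the central value. See also \cite{HK,PS}.
\end{proof}

\subsection{The spectral curve}\label{SectionSpectral}
A \emph{Fredholm series} over a disc is an entire series in $T$ with constant term $1$ whose coefficients are functions on the disc. The irreducible components of its zero locus are again zero loci of Fredholm series \cite[Section 4]{Con}.

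The even characters $\kappa$ of $\Z_2^\times$ form an open unit disc with coordinate $w=\kappa(5)-1$. Let
$$P(w,T)=\det(1-TU)=1+c_1(w)T+c_2(w)T^2+\cdots,\qquad c_i\in\Z_2[[w]],$$
be the Fredholm series of $U=U_2$ on overconvergent cusp forms of tame level one \cite{C,CM,B}. Classical cusp forms of weight $k$, level $2^M$ and character $\chi$ are overconvergent of weight $\kappa(b)=b^k\chi(b)$. A \emph{slope} is the valuation of a non-zero eigenvalue of $U$.

\begin{proposition}\label{PropSpectral}
\begin{enumerate}
\item[a)] If $0<v(w)<3$, the slopes are $v(w),2v(w),3v(w),\dots$, each with multiplicity one. Let $\chi_8$ be the even character of conductor $8$. For even $k\geqslant4$, the slopes on $S_k(\Gamma_0(8),\chi_8)$ are $1,2,\dots,k-2$.
\item[b)] No non-trivial Fredholm factor of $P$ is a polynomial in $T$.
\item[c)] There is $H_0$ such that in every large even weight some cuspidal eigenform $f$ of level one has $v(a_2(f))\leqslant H_0$.
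\end{enumerate}
\end{proposition}
\begin{proof}
Part a) is the main theorem of \cite{BK} and its corollary.

A polynomial factor would give an irreducible component of the eigencurve of finite degree over weight space. Hattori and Newton \cite{HN} prove that every such component is finite over weight space. The norm of $U$ would then be a nowhere vanishing function on the open disc, hence of constant valuation. By a), this valuation is a positive multiple of $v(w)$ near the boundary. This contradiction proves b).

Part c) is contained in \cite{E}; here is a short proof. By a), $c_1$ has one zero and $c_2$ has three, all of valuation at least $3$. Each series is a unit times the monic polynomial with these zeros. In weight $14$, that is at $w_{14}=5^{14}-1$, the classical eigenvalues come from the two newforms of level $2$ and have the form $\pm2^6$. All other slopes are at least $13$ by Coleman's classicality theorem \cite{C96}. Hence $v(c_1(w_{14}))\geqslant7$ and $v(c_2(w_{14}))=12$. So the zero of $c_1$ has $v(w-w_{14})\geqslant7$, while the zeros of $c_2$ have $v(w-w_{14})\leqslant6$.

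Thus $c_1$ and $c_2$ have no common zero, and the smallest slope is bounded on the compact set $8\Z_2$. For large $k$ the corresponding eigenform is classical. It is old, since newforms of level $2$ have slope $k/2-1$.
\end{proof}

We need a double cover of the weight disc. For $\epsilon\in\{0,1\}$, let $\Tcal_\epsilon$ be the disc of characters $t$ of $\Z_2^\times$ with $t(-1)=(-1)^\epsilon$, with coordinate $x=t(5)-1$. We send $t$ to $\kappa(b)=b^{k_0}t(b)^2$, so that $w(x)=5^{k_0}(1+x)^2-1$. Let
$$\Zcal\subset\Tcal_\epsilon\times\mathbf A^1$$
be the zero locus of $P(w(x),T)$. On the annulus $0<v(x)<1$ we have $v(w)=2v(x)$. By a), the part of $\Zcal$ above it is a disjoint union of copies $\Zcal_1,\Zcal_2,\dots$ of this annulus, with $v(T)=-2i\,v(x)$ on $\Zcal_i$.

\begin{lemma}\label{LemmaComponents}
Every irreducible component of $\Zcal$ contains infinitely many $\Zcal_i$. An affinoid contains only finitely many points of $\Zcal$ at which $T$ is a multiple root of $P(w(x),\cdot)$.
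\end{lemma}
\begin{proof}
Suppose a component contains finitely many $\Zcal_i$. Its Fredholm series $Q(x,T)$ then has bounded degree in $T$ on the annulus, so it is a polynomial. The product $Q(x,T)Q(-2-x,T)$ depends only on $(w,T)$ and divides $P^2$. This contradicts b). For the second claim, $\partial P/\partial T$ does not vanish on $\Zcal_i$, so it vanishes identically on no component.
\end{proof}

\section{Periods}

\subsection{Invariant trilinear functionals}
Let $\ell$ be any prime and $\mu$ a unitary character of $\Q_\ell^\times$. Functions in $\Pi_\ell$ have bounded support and satisfy $W(\xi)\ll|\xi\xi'|_\ell^{1/2-\vartheta}$ for some $\vartheta<1/4$, by \cite{KS}. Therefore
$$Z_\mu(W)=\int_{\Q_\ell^\times}W(y\delta)\mu(y)^{-1}|y|_\ell^{-1/2}\,d^\times y$$
converges absolutely.

\begin{lemma}\label{LemmaLocal}
Every linear form $\Lambda$ on $\Pi_\ell$ such that
$$\Lambda\big(n(x)a(y)W\big)=\mu(y)|y|_\ell^{1/2}\Lambda(W)\qquad(x\in\Q_\ell,\ y\in\Q_\ell^\times)$$
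is a multiple of $Z_\mu$. Moreover, $\Pi_\ell$ has a non-zero $\GL_2(\Z_\ell)$-invariant vector.
\end{lemma}
\begin{proof}
The form $Z_\mu$ has this equivariance. Averaging over $n(x)$ shows that $\Lambda(W)$ does not change when $W$ is cut off to a set $\Tr\,\xi\in\ell^j\Z_\ell$.

Let $\Pi_\ell^0$ be the space of $W$ which vanish near $0\in E_\ell$. On $\Pi_\ell^0$, it follows that $\Lambda$ factors through the restriction to $\Q_\ell^\times\delta$, which maps onto $C_c^\infty(\Q_\ell^\times)$. By uniqueness of Haar measure, $\Lambda-cZ_\mu$ vanishes on $\Pi_\ell^0$ for some $c$.

The quotient $\Pi_\ell/\Pi_\ell^0$ is the finite dimensional space of germs at $0$. The eigenvalues of $a(\ell)$ on it have modulus at most $\ell^{2\vartheta-1}<\ell^{-1/2}$. Hence $\Lambda=cZ_\mu$.

By Frobenius reciprocity, $Z_1$ gives a non-zero $\GL_2(\Q_\ell)$-map from $\Pi_\ell$ to the irreducible representation $1\boxplus1$. Lift the spherical vector and average over $\GL_2(\Z_\ell)$.
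\end{proof}

\subsection{A first non-zero period}
Choose $W=\otimes W_\ell\neq0$ invariant under $\GL_2(\widehat\Z)$. From now on, $W^{(2)}$ is its component away from $2$.

\begin{proposition}\label{PropSeed}
Under \textup{(H1)}, there is a visible $\pi$ of level one. Under \textup{(H1)} and \textup{(H2)}, there is one in each of the two even classes of weights modulo $4$.
\end{proposition}
\begin{proof}
The forms $[W]_\tau$ have level one. So we must show that they do not all vanish, respectively that they do not all vanish for $\tau$ of a given parity.

The function $W$ on the finite ideles is invariant under an open subgroup $\mathfrak U$ of the unit ideles which contains $\widehat\Z^\times$. We may take $\mathfrak U$ stable under conjugation. Let $C$ be the quotient of the finite ideles by $\mathfrak U$ and by the totally positive elements of $E$. It is finite, and its characters are Hecke characters trivial on $\A_\Q^\times$. Let $S$ be a finite set of rational primes outside of which all data are unramified.

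\smallskip
\emph{We first show that $W(\xi)\neq0$ for some $\xi\gg0$.} Let $C_0\subset C$ be generated by the classes which contain infinitely many ideals $\mathfrak a$ of the form $\mathfrak p$ or $\mathfrak p^2$ with $\lambda_\Pi(\mathfrak a)\neq0$. Note that $\lambda_\Pi(\mathfrak p)=0$ implies $\lambda_\Pi(\mathfrak p^2)\neq0$. So if $\eta$ is a character of $C/C_0$, then for almost all $\mathfrak p$ either $\eta(\mathfrak p)=1$, or $\lambda_\Pi(\mathfrak p)=0$ and $\eta(\mathfrak p)=-1$. By strong multiplicity one $\Pi\otimes\eta\cong\Pi$, and (H1) gives $C_0=C$.

Hence every class contains an ideal $\mathfrak a$ prime to $S$ with $\lambda_\Pi(\mathfrak a)\neq0$. Choose an idele $y$ supported on $S$ with $W(y)\neq0$, and such an $\mathfrak a$ in the inverse class. Their product is represented by the required $\xi$.

The Jacobi polynomials span all polynomials. So \eqref{Jacobi}, with $n=\Tr\,\xi$, is non-zero for some $\tau$. This proves the first assertion.

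\smallskip
\emph{Now suppose that $[W]_\tau=0$ for all $\tau$ of one parity.} Fix $n$ and write $\xi_1/n=\sin^2(\theta_\xi/2)$ with $0<\theta_\xi<\pi$, so that $\theta_{\xi'}=\pi-\theta_\xi$. Darboux's asymptotic formula \cite[Theorem 8.21.8]{Sz} applied to \eqref{Jacobi} gives
$$\sum_{\xi\gg0,\ \Tr\,\xi=n}W(\xi)(\xi_1\xi_2)^{1/4}\cos(\tau\theta_\xi+\phi_\xi)=O(1/\tau)$$
for these $\tau$, with real $\phi_\xi$ independent of $\tau$. Along a progression of difference $2$, the left side is a finite sum of geometric sequences with ratios $e^{\pm2i\theta_\xi}$. It tends to zero, so the total coefficient of each ratio vanishes. For $\xi\neq\xi'$, the ratio $e^{2i\theta_\xi}$ comes only from $\xi$ and $\xi'$. Therefore
$$|W(\xi)|=|W(\xi')|\qquad\text{for all }\xi\gg0 .$$

Fix $\xi\gg0$ with $W(\xi)\neq0$, and enlarge $S$ so that $\xi$ is an $S$-unit. Multiplying $\xi$ by a suitable generator of $\mathfrak a$, we obtain $|\lambda_\Pi(\mathfrak a)|=|\lambda_\Pi(\mathfrak a')|$ for every $\mathfrak a$ which is prime to $S$ and trivial in $C$.

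Apply this to products of $\#C$ distinct primes from one class. If infinitely many primes of the class have $\lambda_\Pi(\mathfrak p)\neq0$, we get $|\lambda_\Pi(\mathfrak p')|=\rho|\lambda_\Pi(\mathfrak p)|$ on the class for a constant $\rho>0$ with $\rho^{\#C}=1$. Otherwise $\lambda_\Pi(\mathfrak p)$ and $\lambda_\Pi(\mathfrak p')$ both vanish for almost all $\mathfrak p$ in the class. Thus $|\lambda_\Pi(\mathfrak p)|=|\lambda_\Pi(\mathfrak p')|$ for almost all $\mathfrak p$.

So $\Pi$ and its conjugate have the same adjoint lift. By multiplicity one for $\mathrm{SL}_2$ \cite[Theorem 4.1.2]{R}, they are twists of each other. This contradicts (H2).
\end{proof}

\subsection{Periods as poles}
A character $t$ is \emph{classical} if $t(b)=b^\tau\psi(b)$, with $\tau\in\Z_{\geqslant0}$ and $\psi$ of finite order. We then put $k=k_0+2\tau$. The set
$$\Omega=\{\xi\in E_2\ :\ b(\xi)\in\Z_2^\times,\ \Tr\,\xi\in4\Z_2\}$$
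is compact and open in $E_2^\times$. Let $W_\psi\in\Pi_2$ be equal to $\psi(b(\xi))$ on $\Omega$ and to $0$ elsewhere. This vector is fixed by $n(\Z_2)$, and $a(y)$ acts on it by $\psi(y)$ for $y\in\Z_2^\times$. Hence $[W^{(2)}\otimes W_\psi]_\tau$ lies in $S_k(\Gamma_0(2^M),\psi^2)$ for large $M$. For odd $N\geqslant1$, define
$$G_N(t,T)=\delta_1^{-\tau}\sum_{j\geqslant0}a_{2^jN}\big([W^{(2)}\otimes W_\psi]_\tau\big)\,T^j .$$
This is a rational function of $T$. Its poles are inverses of eigenvalues of $U$, so they lie on $\Zcal$.

A \emph{refined representation} is a pair $(\pi,\mu)$ with $\pi\in\mathscr A_k$, $k\geqslant k_0$ and $\pi_2\cong\mu\boxplus\mu^{-1}$. The character $\mu$ is unitary by Deligne's theorem. Put $\psi=\mu|_{\Z_2^\times}$ and $\alpha=2^{(k-1)/2}\mu(2)$. The function $\mu|\cdot|_2^{1/2}\mathbf 1_{\Z_2}\in\pi_2$ gives a cusp form $f_{\pi,\mu}$ of character $\psi^2$ with $U$-eigenvalue $\alpha$. We obtain a point
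$$z(\pi,\mu)=(b^\tau\psi,\ \alpha^{-1})\in\Zcal .$$

\begin{proposition}\label{PropPole}
If $\pi$ is visible, then $z(\pi,\mu)$ is a pole of $G_N$ for some $N$. The converse holds if $\alpha^{-1}$ is a simple root of $P$ at this weight.
\end{proposition}
\begin{proof}
Near $0$, a function in $\pi_2$ has the form
$$|y|_2^{1/2}\big(c\,\mu(y)+c'\mu(y)^{-1}\big)\quad(\mu^2\neq1),\qquad |y|_2^{1/2}\mu(y)\big(c\,v(y)+c'\big)\quad(\mu^2=1).$$
If $\pi$ is visible, then $B_\pi$ is onto. So $c\circ B_\pi$ is a non-zero form as in Lemma \ref{LemmaLocal}. Since $Z_\mu(W_\psi)\neq0$, the function $B_\pi(W_\psi)$ has $c\neq0$.

If $\psi^2\neq1$, the action of $a(\Z_2^\times)$ forces $c'=0$. If $\psi^2=1$ and $\mu^2\neq1$, then $\mu(2)\neq\mu(2)^{-1}$. In all cases, the term of $\pi$ in \eqref{Decomposition} contributes a pole to $G_1$ at $T=\alpha^{-1}$. Its contribution to $G_N$ is the same series multiplied by $\psi(N)N^{(k-1)/2}\lambda_\pi(N)$. The functions $N\mapsto\lambda_\pi(N)$ are linearly independent for distinct $\pi$, so the pole survives for some $N$.

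Conversely, suppose $G_N$ has a pole at $\alpha^{-1}$. Then the component of the bracket in some visible $\widetilde\pi$ has a non-zero projection to the generalized $\alpha$-eigenspace of $U$. If the root is simple, this space is spanned by $f_{\pi,\mu}$. Since $U$ acts only at the prime $2$, we get $\widetilde\pi=\pi$.
\end{proof}

\subsection{Varying the weight}\label{SectionVary}
We now regard $\tau=\log t(5)/\log5$ and $k=k_0+2\tau$ as analytic functions on $\Tcal_\epsilon$. Let $\Dcal\subset\Tcal_\epsilon$ be a closed disc containing $\|x\|\leqslant\frac14$. Choose $m\geqslant4$ such that, on $\Dcal$,
\begin{equation}\label{Choicem}
\|\tau\|\leqslant2^{m-4}\qquad\text{and}\qquad t(b)=b^\tau\ \text{ for }b\in1+2^m\Z_2 .
\end{equation}
The binomial series for $b^\tau$ then extends $t$ to $\Z_2^\times(1+2^m\Ocal)$. Put $c(\xi)=\xi_1^{k_1/2}\xi_2^{k_2/2}W^{(2)}(\xi)$; this is $2$-adically bounded for $\xi\in\Omega$. For $n\in2^{m+1}\Z$, define
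\begin{equation}\label{Defh}
h_l(t;n)=p_l(\tau)\sum_{\substack{\xi\gg0,\ \xi\in\Omega\\ \Tr\,\xi=n}}c(\xi)\,t(\xi_1/\delta_1)\,\xi_1^{-l},
\qquad G_{N,l}(t,T)=\sum_{j>m}(2^jN)^lh_l(t;2^jN)\,T^j .
\end{equation}
The series $G_{N,l}$ converges on $\Dcal\times\{\|T\|<2^l\}$. For classical $t$, formula \eqref{Bracket} gives
\begin{equation}\label{Specialization}
G_N(t,T)=\sum_{l=0}^{\tau}\frac{(-1)^l}{d_l(k)}\,G_{N,l}(t,T)+(\text{polynomial in }T),
\end{equation}
and $G_{N,l}(t,T)=0$ for $l>\tau$. The following statement is proved in Section \ref{SectionLocal}.

\begin{proposition}\label{PropMeromorphic}
There is a Fredholm series $R$ over $\Dcal$ such that all the products $R\,G_{N,l}$ are analytic on $\Dcal\times\mathbf A^1$.
\end{proposition}

For $J\geqslant0$, the function
$$G_N^J=\sum_{l=0}^J(-1)^l\,\frac{d_J(k)}{d_l(k)}\,G_{N,l}$$
is thus meromorphic on $\Dcal\times\mathbf A^1$. Its polar locus lies in the zero locus of $R$, so it contains no line $t=\text{constant}$. We have
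$$G_N^{J+1}=(k-2-J)\,G_N^J\pm G_{N,J+1}.$$
Hence $G_N^J$ and $G_N^{J+1}$ have the same polar locus in $\|T\|<2^{J+1}$. Changing $m$ only adds a polynomial in $T$. These loci therefore glue, as $J$ and $\Dcal$ grow, to a closed analytic set
$$\Pscr_N\subset\Tcal_\epsilon\times\mathbf A^1,$$
which is empty or of pure dimension one.

\begin{lemma}\label{LemmaPolar}
\begin{enumerate}
\item[a)] If $t$ is classical and $G_N(t,\cdot)$ has a pole at $T$ with $\|T\|<2^{k-1}$, then $(t,T)\in\Pscr_N$.
\item[b)] In any affinoid, all but finitely many points of $\Pscr_N$ with classical $t$ are poles of $G_N(t,\cdot)$.
\item[c)] $\Pscr_N$ is a union of irreducible components of $\Zcal$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $t$ be classical with $k\geqslant J+2$. Then $d_J(k)\neq0$. By \eqref{Specialization}, the functions $G_N(t,\cdot)$ and $G_N^J(t,\cdot)$ have the same poles in $\|T\|<2^{J+1}$. Taking $J=k-2$ gives a).

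For b), choose $J$ such that the affinoid lies in $\|T\|<2^{J+1}$. It contains finitely many points of indeterminacy of $G_N^J$, and it lies above finitely many classical $t$ with $k<J+2$. At the remaining points the restriction has a pole.

For c), consider an irreducible component of $\Pscr_N$ over $\Dcal$. It is the zero locus of a Fredholm series, which specializes to $1$ at only finitely many points of $\Dcal$. So it has a point above $t(b)=b^{\tau_0}$ for some integer $\tau_0\geqslant0$. By continuity of Newton polygons, it has points of the same slope above $b^{\tau_0+2^i}$ for all large $i$. By b), infinitely many of them lie on $\Zcal$. They belong to one affinoid, so the whole component lies in $\Zcal$.
\end{proof}

We put $\Pscr=\bigcup_N\Pscr_N$. This is again a union of components of $\Zcal$, and only finitely many components meet a given affinoid. Combining Lemma \ref{LemmaComponents}, Proposition \ref{PropPole} and Lemma \ref{LemmaPolar}, we obtain two rules for the points $z(\pi,\mu)$ above $\Tcal_\epsilon$.
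\begin{enumerate}
\item[(R1)] If $\pi$ is visible and $v(\alpha)<k-1$, then $z(\pi,\mu)\in\Pscr$.
\item[(R2)] Given an affinoid, $\pi$ is visible for all but finitely many of the points $z(\pi,\mu)\in\Pscr$ which lie in it.
\end{enumerate}

\subsection{A reciprocity between slopes}

\begin{proposition}\label{PropReciprocity}
If $\Pscr$ is not empty, then $\Pscr=\Zcal$.
\end{proposition}
\begin{proof}
By Lemma \ref{LemmaComponents}, $\Pscr$ contains some $\Zcal_i$. For $\tau\geqslant0$, let $\psi$ be the character with $\psi(5)=\sqrt{-1}$ and $\psi(-1)=(-1)^{\tau+\epsilon}$. Then $\psi^2=\chi_8$. Both $b^\tau\psi$ and $b^\tau\psi^{-1}$ lie in $\Tcal_\epsilon$, on the circle $v(x)=\frac12$.

Let $k=k_0+2\tau$ be large. By Proposition \ref{PropSpectral} a), there is a newform of slope $i$ in $S_k(\Gamma_0(8),\chi_8)$. Its local representation at $2$ is a principal series with one unramified character. Twisting by $\psi^{-1}$ gives $\pi\in\mathscr A_k$, and the newform is $f_{\pi,\mu}$ for a character $\mu$ extending $\psi$.

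As $k$ varies, the points $z(\pi,\mu)\in\Zcal_i$ are distinct and stay in one affinoid. By (R2), $\pi$ is visible for all large $k$.

Visibility does not depend on the refinement, so we replace $\mu$ by $\mu^{-1}$. This replaces $\psi$ by $\psi^{-1}$ and $\alpha$ by $2^{k-1}/\alpha$. Hence
\begin{equation}\label{Symmetry}
z(\pi,\mu)\in\Zcal_i,\qquad z(\pi,\mu^{-1})\in\Zcal_{i'},\qquad i+i'=k-1.
\end{equation}
By (R1), the second point lies in $\Pscr$. The only branch of $\Zcal$ through it is $\Zcal_{i'}$, which is irreducible. So $\Zcal_{i'}\subset\Pscr$.

We have shown that $\Pscr$ contains $\Zcal_{i'}$ for all large $i'$ of parity opposite to $i$. Starting again from one of these, we see that $\Pscr$ contains all but finitely many annuli. By Lemma \ref{LemmaComponents}, it contains every component of $\Zcal$.
\end{proof}

\subsection{The non-vanishing theorem}

\begin{theorem}\label{Theorem}
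Let $\Pi$ be as in Section \ref{SectionHilbert} and assume \textup{(H1)} and \textup{(H2)}. For every $H$, we have
$$L(\As\,\Pi\otimes f,\tfrac12)\neq0$$
for all but finitely many normalized cuspidal eigenforms $f$ of level one with $v(a_2(f))\leqslant H$. Under \textup{(H1)} alone, the same holds for the weights in one of the two even classes modulo $4$, this class being independent of $H$.
\end{theorem}
\begin{proof}
Let $\pi$ be a visible representation of level one, as given by Proposition \ref{PropSeed}. Write its weight as $k=k_0+2\tau$ and take $\epsilon\equiv\tau\bmod2$. One of its refinements has $v(\alpha)\leqslant(k-1)/2$. By (R1) the set $\Pscr$ is not empty, so $\Pscr=\Zcal$.

Now let $f$ have weight $k>\max(k_0,2H+1)$ with $k\equiv k_0+2\epsilon\bmod4$, and suppose $v(a_2(f))\leqslant H$. One refinement of $f$ has slope at most $H$. Its point lies in the affinoid $\|x\|\leqslant\frac14$, $\|T\|\leqslant2^{\lceil H\rceil}$. Distinct weights give distinct points, and each weight has finitely many eigenforms. By (R2), all but finitely many such $f$ generate a visible representation. We conclude by Proposition \ref{PropIchino}.
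\end{proof}

\begin{corollary}\label{Corollary}
Let $\Pi_1,\dots,\Pi_r$ satisfy \textup{(H1)} and \textup{(H2)}, possibly over different algebras $E$. In every sufficiently large even weight $k$, there is a cuspidal eigenform $f$ of level one with
$$\prod_{i=1}^rL(\As\,\Pi_i\otimes f,\tfrac12)\neq0 .$$
Let also $g_1,\dots,g_s$ be non-dihedral holomorphic newforms. If $k$ is large and divisible by $4$, we may require in addition that $L(f,\frac12)$ and all the $L(\Ad\,g_j\otimes f,\frac12)$ are non-zero.
\end{corollary}
\begin{proof}
Apply Theorem \ref{Theorem} with $H=H_0$ from Proposition \ref{PropSpectral} c). For the second part, we may assume $s\geqslant1$. The pair $(g_j,\overline g_j)$ satisfies (H1), and its triple product with $f$ is the product of the entire functions $L(f,\cdot)$ and $L(\Ad\,g_j\otimes f,\cdot)$. The first vanishes at $\frac12$ when $k\equiv2\bmod4$. So the class given by the theorem is $k\equiv0\bmod4$.
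\end{proof}

\section{Local Computations}\label{SectionLocal}

It remains to prove Proposition \ref{PropMeromorphic}. We keep $\Dcal$ and $m$ from \eqref{Choicem}. We shall place the series
$$\mathbf F=\sum_{n\in2^{m+1}\Z}\ \sum_{l\geqslant0}h_l(t;n)X^lq^n$$
in a Banach $A(\Dcal)$-module on which $U$ is compact.

For odd $b$ with $0<b<2^m$, let $\Omega_b$ be the set of $\xi\in E_2$ with $b(\xi)\equiv b\bmod2^m$ and $\Tr\,\xi\in2^{m+1}\Z_2$. Put
$$\mathbf D_{b,i}=\mathbf D_i(W^{(2)}\otimes\mathbf 1_{\Omega_b}).$$
We fix $M\geqslant m$ so large that all the $\mathbf D_{b,i}$ are nearly holomorphic forms for $\Gamma_1(2^M)$. This condition does not depend on $i$.

\subsection{Overconvergent functions}
Let $\Ical$ be the connected component containing the cusp $\infty$ of the ordinary locus of $X_1(2^M)$ over $\C_2$. It is an affinoid. Let $V$ be the operator $q\mapsto q^2$. We use the following standard facts \cite{K,C,B}.
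\begin{enumerate}
\item[(O1)] The supremum norm of a function on $\Ical$ is the supremum of its $q$-coefficients.
\item[(O2)] On $\Ical$ there is a nowhere vanishing form of weight one with $q$-expansion $\equiv1\bmod2^M$. The Eisenstein series $E_2=1-24q-\cdots$ is the $q$-expansion of a form of weight two on $\Ical$.
\item[(O3)] The operator $V$ preserves overconvergent forms. There is a cofinal family of affinoid strict neighbourhoods $\Vcal$ of $\Ical$ such that $U$ is compact on $A(\Vcal)$.
\end{enumerate}

\begin{lemma}\label{LemmaGrowth}
Let $\Sigma$ be a finite set of points outside $\Ical$, and let $\rho>1$. If $\Vcal$ is small enough, then
$$\|g\|_{\Vcal}\ll\rho^{D}\|g\|_{\Ical}$$
for all $D\geqslant0$ and all rational functions $g$ whose poles lie in $\Sigma$ and have order at most $D$.
\end{lemma}
\begin{proof}
An affinoid in a smooth projective curve has the form $\{\|\zeta\|\leqslant1\}$ for a rational function $\zeta$ \cite{FM}. For each $Q\in\Sigma$ which is not a pole of $\zeta$, multiply $g$ by $(1-\zeta/\zeta(Q))^D$. This factor has absolute value $1$ on a fixed strict neighbourhood of $\Ical$. We may thus assume that the poles of $g$ are poles of $\zeta$, of order $O(D)$.

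The functions regular away from the poles of $\zeta$ form a free $\C_2[\zeta]$-module. A basis of it is also a basis of $A(\Ical)$ over $\C_2\langle\zeta\rangle$. The coordinates of $g$ are the traces of $g$ against the dual basis, so they are polynomials of degree $O(D+1)$. Their Gauss norms are $O(\|g\|_\Ical)$, because $\Ical$ is reduced. On $\|\zeta\|\leqslant\rho_1$ we obtain $\|g\|\ll\rho_1^{O(D)}\|g\|_\Ical$. Take $\rho_1$ close to $1$.
\end{proof}

Meromorphic forms without poles on $\Ical$ are dense among the forms on $\Ical$. By (O2), we can therefore choose meromorphic forms $e$ and $e_2$, of weights $1$ and $2$ and regular on $\Ical$, such that $e$ has no zero on $\Ical$ and
$$e\in1+2^m\Ocal[[q]],\qquad \eta:=4^{-m}\big(\tfrac1{12}E_2-e_2\big)\in2\Ocal[[q]].$$
Put
$$Y=\frac{\frac1{12}E_2+X-e_2}{4^me^2}=e^{-2}\big(4^{-m}X+\eta\big).$$
A nearly holomorphic form is a polynomial in $\frac1{12}E_2+X$ with holomorphic modular coefficients. Hence $\mathbf D_{b,i}/e^{k_0+2i}$ is a polynomial in $Y$. Its coefficients are rational functions whose poles have order $O(i+1)$ and lie in a fixed finite set outside $\Ical$.

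The change of variable between $Y$ and $4^{-m}X$ is invertible over $\Ocal[[q]]$. So by (O1), the norm of an element of $A(\Ical)\langle Y\rangle$ is the supremum of the coefficients of its expansion in $q$ and $4^{-m}X$.

\subsection{Powers of the raising operator}
Define the Banach module
$$\mathscr B=A(\Dcal)\,\widehat\otimes\,A(\Vcal)\langle Y\rangle .$$

\begin{lemma}\label{LemmaFamily}
If $\Vcal$ is small enough, then $e^{-k}\mathbf F$ is the expansion of an element of $\mathscr B$.
\end{lemma}
\begin{proof}
Fix $b$ and consider the finite differences
$$g_r=\sum_{i=0}^r(-1)^{r-i}\binom ri\frac{\mathbf D_{b,i}}{(b\delta_1)^i\,e^{k_0+2i}}\qquad(r\geqslant0).$$
For $\xi\in\Omega_b$, the series $u_\xi=\xi_1/(b\delta_1e^2)$ lies in $1+2^m\Ocal[[q]]$. The polynomial $p_l$ is integer valued and has degree $2l$, so $p_l(i)=\sum_{\nu\leqslant2l}\gamma_{l,\nu}\binom i\nu$ with $\gamma_{l,\nu}\in\Z$. Inserting \eqref{Raising}, we find
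\begin{equation}\label{Difference}
g_r=e^{-k_0}\sum_{\xi\gg0,\ \xi\in\Omega_b}c(\xi)q^{\Tr\,\xi}\sum_{l\geqslant0}\Big(\frac X{\xi_1}\Big)^l\sum_{\nu\leqslant\min(2l,r)}\gamma_{l,\nu}\binom r\nu u_\xi^\nu(u_\xi-1)^{r-\nu}.
\end{equation}
The inner sum has norm at most $2^{-m(r-2l)}$. Since $\|\xi_1\|=\|\delta_1\|\geqslant1$, the factor $(X/\xi_1)^l$ has norm at most $2^{-2ml}$. Hence $\|g_r\|_\Ical\ll2^{-mr}$. The coefficients of $g_r$ have poles of order $O(r+1)$, so for small $\Vcal$ Lemma \ref{LemmaGrowth} gives
$$\|g_r\|_\Vcal\ll2^{-(m-1)r}.$$
By \eqref{Choicem} we have $\|\binom\tau r\|\leqslant2^{(m-3)r}$. Therefore $\sum_r\binom\tau rg_r$ converges in $\mathscr B$. Now
$$\sum_{r\geqslant\nu}\binom\tau r\binom r\nu u^\nu(u-1)^{r-\nu}=\binom\tau\nu u^\tau,$$
so by \eqref{Difference} the expansion of this element is
$$e^{-k}\sum_{\xi\gg0,\ \xi\in\Omega_b}c(\xi)\Big(\frac{\xi_1}{b\delta_1}\Big)^\tau\sum_{l\geqslant0}p_l(\tau)\Big(\frac X{\xi_1}\Big)^lq^{\Tr\,\xi}.$$
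Multiplying by $t(b)$ and summing over $b$ gives $e^{-k}\mathbf F$.
\end{proof}

\subsection{The operator $U$}
Extend $U$ and $V$ to series in $q$ and $X$ by
$$U\sum a_n(X)q^n=\sum a_{2n}(2X)q^n,\qquad V\sum a_n(X)q^n=\sum a_n(X/2)q^{2n}.$$
We have $U(V(F_1)F_2)=F_1\,U(F_2)$. Put $u=e/Ve$ and $\beta=e^{-2}(\eta-2V\eta)$. Then
$$Y=2u^{-2}\,V(Y)+\beta .$$
Both $u$ and $\beta$ are overconvergent functions. This follows from (O3) and from the fact that $E_2-2VE_2$ is a classical form of level $2$. On $\Ical$ they satisfy $\|u-1\|\leqslant2^{-m}$ and $\|\beta\|\leqslant\frac12$. We shrink $\Vcal$ so that
$$\|u-1\|_\Vcal\leqslant2^{1-m},\qquad\|\beta\|_\Vcal\leqslant1 .$$
Then $u^k$ is a unit of norm $1$ in $A(\Dcal\times\Vcal)$. For $g\in A(\Dcal\times\Vcal)$ we obtain
\begin{equation}\label{OperatorU}
e^{-k}\,U\big(e^kg\,Y^l\big)=\sum_{i=0}^l\binom li2^i\,U\big(u^{k-2i}\beta^{l-i}g\big)\,Y^i .
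\end{equation}
The right side defines a continuous $A(\Dcal)$-linear operator $\mathbf U$ on $\mathscr B$. Its $Y^i$-component is $2^iU$ composed with an operator of norm at most $1$. By (O3), $\mathbf U$ is a limit of compact operators, so it is compact.

Let $R=\det(1-T\mathbf U)$. The Fredholm resolvent $R\cdot(1-T\mathbf U)^{-1}$ is entire in $T$ \cite{Se,C}. We apply it to the element $\mathbf g\in\mathscr B$ given by Lemma \ref{LemmaFamily}. Multiplying an element of $\mathscr B$ by $e^k$ and taking the coefficient of $q^NX^l$ is a continuous $A(\Dcal)$-linear form. Its value on $\mathbf U^j\mathbf g$ is $2^{jl}h_l(t;2^jN)$ for $j>m$, and $0$ otherwise. By \eqref{Defh}, the series $R\,G_{N,l}$ is therefore entire. This proves Proposition \ref{PropMeromorphic}.\qed

\end{document}
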